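\documentclass[11pt]{article} 
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\Lloc}{L^1_{\rm loc}}

\begin{document}

\title{A Weyl law for the resonances of hydrogen in a constant electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the asymptotic distribution of the resonances of $-\Delta-Z/|x|+fx_1$ in three dimensions. As $f\to0$ they fill the sector $-2\pi/3\le\arg z\le0$ with density $f^{-3}\rho(z)$. At fixed $f$ the number of modulus at most $r$ is asymptotic to a constant times $r^{9/2}$. The function $\rho$ is given by elliptic integrals and is the same for all $Z\ne0$. The law persists when we add any bounded potential of compact support which is symmetric about the field axis. Without the symmetry we prove a version for almost every coupling constant.
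\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the asymptotic distribution, in the whole complex plane, of the resonances of
$$H_f=-\Delta-Z/|x|+W(x)+fx_1\quad\text{in }L^2(\mathbb R^3).$$
Here $f>0$, the charge $Z$ is real and non-zero, and $W$ is real, bounded and compactly supported. With $Z>0$ and $W=0$ this is the Stark effect in hydrogen, and a radial $W$ models an atom with one valence electron. In one dimension, with no Coulomb term, Froese and Herbst \cite{FH} described the resonances as $f\to0$, following work on other models \cite{HR,HM,JY}. Apart from isolated ones, the resonances collect on the two edges of the sector
$$\mathcal S=\{z:-2\pi/3\le\arg z\le0\}.$$
They left open what happens in this sector in higher dimensions. At fixed field, Korotyaev \cite{K1,K2} counted the resonances of a class of one dimensional operators. Rigorous work on hydrogen has followed single levels in weak fields \cite{GG,H,HaS} and strong fields \cite{BGHS}, or clusters of levels \cite{HV}. Complex Bohr--Sommerfeld rules for hydrogen are familiar in physics (see \cite{IY} and its references). For smooth potentials, Kameoka \cite{Ka} proved a semiclassical upper bound in a strip and a Weyl law for shape resonances. We know of no earlier result giving the order of growth of the number of all resonances of hydrogen. The closest analogue without a field is Zworski's Weyl law for a class of radial potentials \cite{Z}.

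\vspace{.1in}

By a resonance we mean a pole of the continuation of $\chi(H_f-z)^{-1}\chi$ from the upper half plane, where $\chi$ is the indicator function of a ball about the origin. Its multiplicity is the rank of the residue. Neither depends on the ball, and we always count with multiplicity. We construct a locally integrable function $\rho$, homogeneous of degree $5/2$, which is positive almost everywhere in $\mathcal S$ and zero outside. It is given by formula (\ref{rho}) and depends on neither $Z$ nor $W$. The results are these.

\begin{flushleft}
1) Let $W=0$. For every bounded set $\Omega\subset\mathbb C$ whose boundary has area zero,
$$\lim_{f\to0}f^3\,\#\{\text{resonances of $H_f$ in }\Omega\}=\int_\Omega\rho\,dA .$$
In particular every point of $\mathcal S$ is a limit of resonances. See Section \ref{hydrogen}.\\
\vspace{.1in}
2) Let $W=0$ and fix $f>0$. The same section shows that as $r\to\infty$,
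$$\#\{\text{resonances of $H_f$ with }|z|\le r\}\sim c_0f^{-3}r^{9/2},\qquad c_0=\int_{|z|<1}\rho\,dA>0 .$$
3) Both laws hold for every $W$ which is axially symmetric, that is, invariant under rotations about the $x_1$ axis. Thus the resonances which $W$ creates at $f=0$ leave no trace in the limiting density. See Section \ref{perturb}.\\
\vspace{.1in}
4) For arbitrary $W$, law 2) holds with $gW$ in place of $W$ for almost every real $g$. So does law 1) along any given summable sequence of fields. This is also in Section \ref{perturb}.
\end{flushleft}
We do not know whether exceptional $g$ occur in 4). We do not treat $Z=0$.

\vspace{.1in}

In parabolic coordinates a resonance of hydrogen occurs when an eigenvalue of the uphill equation differs by $Z$ from an eigenvalue of the downhill equation. We show that inside $\mathcal S$ the lower parts of these two spectra are exponentially close, although they never meet. The exponentially small differences give a determinant whose logarithm we can compute, and $\rho$ comes from its Laplacian. Among the borrowed tools are the separation used in \cite{GG}, the Loeffel--Martin labelling of eigenvalues by zeros \cite{LMSW}, the functional relations of Sibuya \cite{Sib} in the radial form of \cite{DT}, and Christiansen's use of subharmonicity in a coupling constant \cite{C}.

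\section{Resonances as zeros of a determinant}\label{det}

We treat both limits together. Fix $f_0,r_0>0$, let $0<f\le f_0$ and $r\ge r_0$, and put $h=fr^{-3/2}$. From now on $h$ is small and limits are taken as $h\to0$. The substitution $x=ry/f$ turns $H_f/r$ into
$$P=-h^2\Delta+y_1+(\cW-\eps)/|y|,\qquad \eps=Zf/r^2,\quad \cW(y)=r^{-1}|y|W(ry/f),$$
where
\begin{equation}\label{sizes}
ch^{4/3}\le|\eps|\le Ch,\qquad\|\cW\|_\infty\le Ch,\qquad\operatorname{supp}\cW\subset\{|y|\le Ch^{2/3}\}.
\end{equation}
We write $z$ for the spectral parameter of $P$, and $w=-z$.

Let $\xi=(|y|+y_1)/2$, $\eta=(|y|-y_1)/2$, and let $\varphi$ be the angle about the axis. Then $dy=2|y|\,d\xi\,d\eta\,d\varphi$. On functions $u(\xi,\eta)e^{im\varphi}$ we have $|y|(-h^2\Delta+y_1-z)=L+L'$, where, with $\mu=h|m|/2$,
$$L=-h^2\partial_\xi\xi\partial_\xi+\frac{\mu^2}\xi+w\xi+\xi^2,\qquad
L'=-h^2\partial_\eta\eta\partial_\eta+\frac{\mu^2}\eta+w\eta-\eta^2 .$$
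We take the Friedrichs realization of $L$ and write $L_0$ for its value at $w=0$. We put $L'$ on the contour $\eta=\gamma(s)$, where $\gamma(s)=s$ for $0<s\le1$ and $\gamma(s)=1+e^{i\pi/3}(s-1)$ for $s>1$. Thus $L'$ is defined in $L^2(ds)$ by
$$(\gamma'L'u,u)=\int_0^\infty\Big(h^2\frac\gamma{\gamma'}|u'|^2+\gamma'\Big(\frac{\mu^2}\gamma+w\gamma-\gamma^2\Big)|u|^2\Big)ds$$
on the form domain of $L_0$. In the same way the form of $\gamma'A_m$ defines $A_m(z)=L\otimes1+1\otimes L'$. Let $A=\bigoplus_mA_m$, acting in $L^2(d\xi\,ds\,d\varphi)$. Its form domain is that of $\Lambda=\bigoplus_m(L_0\otimes1+1\otimes L_0+1)$. We fix a large disc $\mathbb D=\{|z|<R\}$ and write $\|\cdot\|_p$ for Schatten norms.

\begin{lemma}\label{schatten}
There is an $M>0$ such that $(A+M)^{-1}$ is holomorphic in $\mathbb D$ and, uniformly in $z$ and $m$,
\begin{gather*}
\|(A_m+M)^{-1}\|\le C(1+\mu)^{-4/3},\qquad\|(A_m+M)^{-1}\|_2^2\le Ch^{-2},\\
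\|(A+M)^{-1}\|_3^3\le Ch^{-3},\qquad\|(L+M)^{-1}\|_1+\|(L'+M)^{-1}\|_1\le C/h .
\end{gather*}
\end{lemma}

\begin{proof}
The arguments of $\gamma'$ and $\gamma/\gamma'$ lie in $[-\pi/3,\pi/3]$, $|\gamma|$ is comparable to $s$, and $-\gamma'\gamma^2=s^2+O(s)$. Hence $\Re(\gamma'(A+M)u,u)\ge c(\Lambda u,u)$ for large $M$, and
$$(A+M)^{-1}=\Lambda^{-1/2}\,O(1)\,\Lambda^{-1/2}\gamma' .$$
The same reasoning applies to $L$ and $L'$ separately. For $k>0$ the eigenvalues of $-h^2\partial_tt\partial_t+\mu^2/t+k^2t$ are $kh(2n+|m|+1)$, $n\ge0$. Using $t^2\ge k^2t-k^4/4$ and optimizing in $k$, we find that
\begin{equation}\label{low}
\text{the $n$th eigenvalue of $L_0$ is at least }\tfrac34\big(h(2n+|m|+1)\big)^{4/3}.
\end{equation}
The bounds follow by summation.
\end{proof}

Define
$$1+X=(A-\eps+\cW)(A+M)^{-1},\qquad D^W(z)={\det}_3(1+X).$$
Recall from \cite{S} that $\log|{\det}_3(1+X)|\le C\|X\|_3^3$, and that this bounds the absolute value of the logarithm if $\|X\|\le1/2$. We write $D$ for $D^W$ when $W=0$, and $D^0$ when also $\eps=0$. For axially symmetric $W$ we have $D^W=\prod_mD^W_m$. Fix $\mu_1$ so large that $\|X\|\le1/2$ in the channels with $\mu>\mu_1$. These factors have no zeros.

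\begin{proposition}\label{link}
Let $\chi$ be the indicator function of a ball in $\{|y|<1\}$. Then $\chi(P-z)^{-1}\chi$ continues meromorphically to $\mathbb C$. Its poles in $\mathbb D$ are the zeros of $D^W$, with the same multiplicities.
\end{proposition}

Since $r$ can be taken as large as we like, this covers every cutoff in the variable $x$.

\begin{proof}
Replace $e^{i\pi/3}$ in $\gamma$ by $\kappa$, where $1/2\le|\kappa|\le2$ and $0<\theta=\arg\kappa\le\pi/3$. Let $\mathfrak a_\kappa$ be the resulting form of $\gamma'(A-\eps+\cW)$ at $z=iY$. Its leading coefficients lie in a sector of opening less than $\pi$. So it gives a Fredholm operator of index zero from the form domain to its dual, holomorphic in $\kappa$.

For $s>1$ every coefficient of $e^{-i\theta}\mathfrak a_\kappa$ has non-positive imaginary part. For $s<1$ the form, apart from the term in $Y$, is half the form of $P$ on $\{\eta<1\}$. That form is bounded below, by Hardy's inequality and because $y_1>-1$ there. Thus for large $Y$, independent of $\kappa$,
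$$-\Im e^{-i\theta}\mathfrak a_\kappa(u)\ge(cY-C)\int(\xi+s)|u|^2\ge\int(\xi+s)|u|^2 .$$
It follows that for $v\in L^2$ the function $u_\kappa=(A-\eps+\cW)^{-1}|y|\chi v$ exists, is holomorphic in $\kappa$, and is bounded in $L^2((\xi+s)d\xi\,ds\,d\varphi)$. By ellipticity it is locally bounded in $H^1$.

As $\kappa\to\kappa_0>0$, any weak limit is an $L^2$ solution of $(P-z)u=\chi v$, written in the real coordinate $s$. It equals $(P-z)^{-1}\chi v$, since $P$ is essentially self-adjoint on $C_0^\infty$ \cite{FL}. So $\chi u_\kappa$ has constant boundary values on a real interval, and is constant. For $\kappa=e^{i\pi/3}$ this gives
$$\chi(P-z)^{-1}\chi=\chi(P_\gamma-z)^{-1}\chi,\qquad P_\gamma-z=(\xi+\gamma)^{-1}(A(z)-\eps+\cW).$$
The operator $P_\gamma$ has compact resolvent in the weighted space above, which gives the continuation. By the Gohberg--Sigal theory \cite[Appendix C]{DZ}, the order of a zero of $D^W$ is the rank of the corresponding Riesz projection $\Pi$ of $P_\gamma$.

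It remains to show that $\chi\Pi\chi$ has the same rank. If $\chi$ annihilates a non-zero vector in the range of $\Pi$, it annihilates an eigenfunction $u$, since $P_\gamma$ is local. By unique continuation $u=0$ for $s<1$. Then $u$ is a weak solution, across $s=1$, of the elliptic equation whose coefficients are the analytic continuations of those for $s>1$. So $u$ is real analytic there and for $s>1$, and $u=0$. The same argument applies on the right, because $P_\gamma$ is symmetric for the pairing $\int uv\,(\xi+\gamma)\gamma'$.
\end{proof}

We will often use compactness of subharmonic functions \cite[Theorem 4.1.9]{Ho}. If a sequence of them on a domain is locally bounded above and does not tend to $-\infty$ locally uniformly, then a subsequence converges in $\Lloc$.

\begin{lemma}\label{crude}
Let $W$ be axially symmetric. The functions $h^2\log|D_m^W|$ are bounded above in $\mathbb D$ and bounded in $\Lloc(\mathbb D)$, uniformly in $m$. The same holds for $D_m^0$.
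\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{schatten}, so a lower bound at one point is enough. Take $w=Ye^{-i\pi/3}$ with $Y$ large. We may assume $R>Y$. Then $\Re\gamma'A_m$ dominates a fixed multiple of the sum of two copies of $-h^2\partial_tt\partial_t+\mu^2/t+Yt$. This sum has eigenvalues $2h\sqrt Y(n+j+|m|+1)$, so it absorbs $\eps$ and $\cW$. Hence the $k$th singular value of
$$(1+X)^{-1}-1=(M+\eps-\cW)(A_m-\eps+\cW)^{-1}$$
is at most $C/(h\sqrt k)$. There are $N=O(h^{-2})$ eigenvalues $x$ of $X$ with $|x|>1/2$. By Weyl's inequality they satisfy
$$\prod|1+x|^{-1}\le\prod_{k\le N}\Big(1+\frac C{h\sqrt k}\Big)\le e^{Ch^{-2}}.$$
All the remaining factors of ${\det}_3$ contribute $e^{O(h^{-2})}$.
\end{proof}

\section{The separated equation}\label{ode}

With $t=\xi$ and $t=e^{-i\pi}\eta$ respectively, both $L\phi=\beta\phi$ and $-L'\phi=\beta\phi$ become
\begin{equation}\label{eq}
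h^2(t\partial_t)^2\phi=p(t)\phi,\qquad p(t)=t^3+wt^2-\beta t+\mu^2 .
\end{equation}
We work on the Riemann surface of $\log t$. Let $\phi=t^{|m|/2}(1+O(t))$ be the regular solution. Let $\psi_0$ be the solution with
$$\psi_0\sim t^{-3/4}\exp\big(-(\tfrac23t^{3/2}+wt^{1/2})/h\big),\qquad t\to\infty,\ |\arg t|<\pi$$
(see \cite{O}). Both are entire in $(w,\beta)$. With $\omega=e^{2\pi i/3}$, the function $\psi_k(t;w,\beta)=\psi_0(\omega^{-k}t;\omega^{2k}w,\omega^k\beta)$ solves (\ref{eq}) and decays for $|\arg t-2\pi k/3|<\pi/3$. Put
$$[u,v]=ht(uv'-u'v),\qquad Q_k(w,\beta)=[\phi,\psi_k].$$
Then $Q_k(w,\beta)=\omega^{k|m|/2}Q_0(\omega^{2k}w,\omega^k\beta)$, so $Q_{k+3}=(-1)^mQ_k$. The asymptotics give $[\psi_k,\psi_{k+1}]=2i$. Hence $\psi_0+\psi_{-2}=T\psi_{-1}$ with $T=[\psi_{-2},\psi_0]/2i$, and
\begin{equation}\label{TQ}
TQ_{-1}=Q_0+(-1)^mQ_1 .
\end{equation}
Differentiating (\ref{eq}) in $\beta$ gives $\partial_\beta Q_k=h^{-1}\int\phi\psi_k\,dt$, along a path from $0$ to $\omega^k\infty$. If $Q_0=0$ then $\phi=c\psi_0$, and so
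\begin{equation}\label{norming}
Q_{\pm1}=\pm2ic\ne0,\qquad\frac{\partial_\beta Q_0}{Q_1}=\frac1{2ih}\int_0^\infty\psi_0^2\,dt .
\end{equation}

Integrating the Green functions over the diagonal, we get $\tr(\beta-L)^{-1}=\partial_\beta\log Q_0$ and $\tr(\beta+L')^{-1}=\partial_\beta\log Q_{-1}$. Therefore
$$E_0:=\frac{Q_0(w,\beta)}{Q_0(w,-M)}=\det\frac{L-\beta}{L+M},\qquad
E_{-1}:=\frac{Q_{-1}(w,\beta)}{Q_{-1}(w,M)}=\det\frac{L'+\beta}{L'+M}.$$
By Lemma \ref{schatten}, for bounded $w$ the zeros $\beta_j$ of any $Q_k(w,\cdot)$ satisfy
\begin{equation}\label{product}
\frac{Q_k(w,\beta)}{Q_k(w,\beta')}=\prod_j\frac{\beta-\beta_j}{\beta'-\beta_j},\qquad\sum_j\frac1{1+|\beta_j|}\le\frac Ch .
\end{equation}
The numerical range of $L$ lies in a fixed parabolic region about the positive axis. So the large zeros of $Q_k$ lie in a thin sector about $\arg\beta=-2\pi k/3$, uniformly in $h$ and $m$.

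The compact resolvent of $A_m$ commutes with those of $L$ and $L'$. Its generalized eigenspaces are therefore sums of tensor products of theirs. Thus the eigenvalues of $A_m$, with multiplicity, are the differences
\begin{equation}\label{spec}
a=\lambda-\tilde\lambda,\qquad Q_0(w,\lambda)=Q_{-1}(w,\tilde\lambda)=0 .
\end{equation}
By (\ref{norming}) none of these vanishes, so $D^0$ has no zeros.

The next statement is the radial form of the Loeffel--Martin theorem (see \cite{LMSW,GG}). We include the argument because we also need the location of the zeros of $\phi$. Let $\Sigma=\{w\ne0:|\arg w|<2\pi/3\}$.

\begin{proposition}\label{LM}
For $w\in\Sigma$ the zeros of $Q_0(w,\cdot)$ are simple. They are holomorphic functions $\lambda_n(w)$, $n\ge0$, positive and increasing in $n$ when $w>0$. If $\alpha=\arg w\ge0$, then $0\le\arg\lambda_n\le\alpha/2$, and the eigenfunction has $\Im(t\phi'\bar\phi)\ne0$ in the sectors
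\begin{equation}\label{sectors}
0<\arg t<\pi/3,\qquad-\pi/3<\arg t<-\alpha/2 .
\end{equation}
The conjugate statements hold for $\alpha\le0$.
\end{proposition}

\begin{proof}
Let $Q_0(w,\beta)=0$, $\alpha\ge0$, and $t=se^{i\theta}$ with $|\theta|<\pi/3$. Then
\begin{equation}\label{flux}
s\partial_s\big(h^2t\phi'\bar\phi\big)=h^2|t\phi'|^2+p|\phi|^2,
\end{equation}
and $t\phi'\bar\phi$ vanishes at $s=0$ and $s=\infty$. Integration shows that $\beta$ is a positive combination of $e^{-i\theta}$, $we^{i\theta}$ and $e^{2i\theta}$. The choices $\theta=0$ and $\theta=-\alpha/2$ give $0\le\arg\beta\le\alpha/2$. Next,
$$s^{-1}\Im p=s^2\sin3\theta+s|w|\sin(\alpha+2\theta)-|\beta|\sin(\arg\beta+\theta).$$
In the sectors (\ref{sectors}) the first and last coefficients have opposite signs, so $\Im p$ changes sign exactly once on the ray. By (\ref{flux}), $\Im(t\phi'\bar\phi)$ cannot vanish.

It follows that the number $n$ of zeros of $\phi$ in $|\arg t|<\pi/3$ is finite and locally constant on $\{Q_0=0,\ w\in\Sigma\}$. Indeed, the asymptotics keep the zeros away from $0$ and $\infty$.

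Suppose $\beta\to\infty$ on this set, with $h$ and $m$ fixed and $w$ in a compact subset of $\Sigma$. Then $\beta^{|m|/2}\phi(t/\beta)$ converges locally uniformly to a multiple of $J_{|m|}(2\sqrt t/h)$, so $n\to\infty$. Thus the part of $\{Q_0=0\}$ with a given $n$ projects properly to $\Sigma$. The number of its points over $w$, counted with multiplicity, is therefore constant. For $w>0$ it is one, by Sturm's theorem.
\end{proof}

Since $\Re\lambda_n>0$, Harnack's inequality and (\ref{low}) give
\begin{equation}\label{growth}
|\lambda_n(w)|\ge c(hn+\mu)^{4/3}
\end{equation}
on compact subsets of $\Sigma$.

\begin{lemma}\label{gap}
For $w>0$ we have $\lambda_{n+1}-\lambda_n\ge2h\sqrt w$.
\end{lemma}

\begin{proof}
The Wronskian of the eigenfunctions $\phi_n,\phi_{n+1}$ has no zero $t_0>0$. Otherwise they would satisfy the same boundary condition at $t_0$, and $\phi_{n+1}$ would have more zeros than $\phi_n$ on each side of $t_0$. Thus $\int_t^\infty\phi_n\phi_{n+1}$ has constant sign. Integrating by parts, we see that $c_j=\int_0^\infty t^j\phi_n\phi_{n+1}\,dt$ has this same sign for $j=1,2$. The identity $[L,[L,t]]=h^2(4wt+6t^2-2L)$ now gives
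$$(\lambda_{n+1}-\lambda_n)^2=h^2(4w+6c_2/c_1)\ge4h^2w.\qedhere$$
\end{proof}

\section{The separated equation for small $h$}\label{smallh}

In estimates involving $\lambda_n$ we assume from now on that $hn$ is bounded, and that $\mu$ and $w$ lie in compact subsets of $(0,\infty)$ and $\Sigma$. All such estimates are uniform under these conditions.

For $w>0$, $\nu\ge0$ and $\mu>0$, let $\lambda(w,\nu,\mu)$ be the value of $\beta$ for which $p$ has roots $t_3<0<t_1\le t_2$ and
\begin{equation}\label{action}
\frac1\pi\int_{t_1}^{t_2}\sqrt{-p(t)}\,\frac{dt}t=\nu .
\end{equation}
With this $\beta$ put
\begin{equation}\label{b}
b(w,\nu,\mu)=2\Phi(t_2),\qquad\Phi(t)=\lim_{\tau\to\infty}\Big(\int_t^\tau\sqrt{p(s)}\,\frac{ds}s-\frac23\tau^{3/2}-w\tau^{1/2}\Big).
\end{equation}
Note that $b(k^2w,k^3\nu,k^3\mu)=k^3b(w,\nu,\mu)$ for $k>0$.

\begin{lemma}\label{limits}
The functions $\lambda$ and $b$ extend holomorphically to $w\in\Sigma$ and are jointly continuous. With $b_n=\Re b(w,hn,\mu)$,
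$$\lambda_n(w)=\lambda(w,hn,\mu)+o(1),\qquad h\log\Big|\frac{\partial_\beta Q_0}{Q_1}(w,\lambda_n(w))\Big|=b_n+o(1).$$
\end{lemma}

\begin{proof}
It is enough to prove locally uniform convergence in $\Sigma$ along every sequence for which $(hn,\mu)$ converges. For $w>0$ the first limit is the semiclassical Weyl law for the self-adjoint operator $L$. Since $\Re\lambda_n>0$, Vitali's theorem extends it to $\Sigma$.

Let $N_n(w)=\int_0^\infty\psi_0(t;w,\lambda_n(w))^2dt$. By (\ref{norming}) and Proposition \ref{LM} it has no zeros in $\Sigma$, and it is positive for $w>0$. On a half line $[t_*,\infty)$ where $\Re p\ge ct^3$, the Liouville--Green approximation \cite[Chapter 6]{O} gives
\begin{equation}\label{LG}
\psi_0=p^{-1/4}e^{\Phi/h}(1+O(h)),\qquad ht\psi_0'=-p^{1/4}e^{\Phi/h}(1+O(h)).
\end{equation}
Near $t=0$ we have $\Re p>0$, so $|\psi_0|$ is increasing there by (\ref{flux}). Gronwall's inequality on the remaining compact interval gives $|N_n|\le e^{C/h}$. By Vitali's theorem we need only show that $h\log N_n\to b$ for $w>0$.

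In that case (\ref{LG}) holds on $[t_2+\delta,\infty)$, and $|\psi_0|$ increases on $(0,t_1-\delta]$. In between, $p\le C\delta$, and the energy $e=(ht\psi_0')^2+(p^2+\delta^2)^{1/2}\psi_0^2$ satisfies $|e'|\le(C\sqrt\delta/h+C_\delta)e$. Hence
$$h\log N_n=2\Phi(t_2+\delta)+O(\sqrt\delta)+o(1).$$
Now let $\delta\to0$.
\end{proof}

The following properties of $b$ are proved in the Appendix.

\begin{lemma}\label{classical}
Let $0<\arg w<2\pi/3$, and take $\beta=\lambda(w,\nu,\mu)$ in $p$.
\begin{enumerate}
\item[(i)] For $\nu\ge0$ we have $\partial_wb\ne0$ and $-\pi/6<\arg(-\partial_wb)<\pi/3$.
\item[(ii)] For $\nu>0$ the roots of $p$ are simple, $b$ is smooth in $(w,\nu)$, and
$$\partial_\nu\Re b=-\frac{|\partial_wb|^2}{4\pi}\int_{\mathbb C}\frac{dA(t)}{|p(t)|}<0 .$$
\item[(iii)] $b\to-\frac43w^{3/2}$ as $(\nu,\mu)\to0$.
\end{enumerate}
\end{lemma}

We need two kinds of separation. First, the zeros of $Q_0(w,\cdot)$ lie in the same closed half plane, upper or lower, as $w$. Rotating this statement and using (\ref{growth}) and $|\arg\lambda_n|\le|\arg w|/2$, we get
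\begin{equation}\label{far}
\operatorname{dist}\big(\lambda_n,\{Q_{\pm1}=0\}\big)\ge c\qquad\text{if }\pm\arg w\ge-\pi/3 .
\end{equation}
Second, the functions $\lambda_n-\lambda_{n'}$ with $n\ne n'$ are locally bounded and have no zeros in $\Sigma$. Lemma \ref{gap} and Harnack's inequality give
\begin{equation}\label{sep}
|\lambda_n-\lambda_{n'}|\ge c\,(h|n-n'|)^C .
\end{equation}
At a fixed large $w>0$ we also have $|\lambda_n-\lambda_{n'}-\eps|\ge h|n-n'|$. So by the two-constants theorem, for each fixed closed disc $\mathcal D\subset\Sigma$,
\begin{equation}\label{sepeps}
\sup_{\mathcal D}|\lambda_n-\lambda_{n'}-\eps|\ge c\,(h|n-n'|)^C .
\end{equation}
These bounds will be combined with
\begin{equation}\label{logsum}
h\sum_{0<h|n-n'|\le\delta}\big(1+\big|\log(h|n-n'|)\big|\big)=O\big(\delta\log(1/\delta)\big).
\end{equation}

\begin{lemma}\label{local}
Let $\arg w\ge0$ and let $\lambda_n$ be a zero of $Q_0$ nearest to $\beta$. As $h+|\beta-\lambda_n|\to0$,
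$$|Q_0(w,\beta)/Q_1(w,\beta)|=|\beta-\lambda_n|\,e^{(b_n+o(1))/h}.$$
\end{lemma}

\begin{proof}
By (\ref{product}) and (\ref{far}), $|Q_1(\beta)/Q_1(\lambda_n)|=e^{o(1)/h}$. Also
$$\frac{Q_0(\beta)}{(\beta-\lambda_n)\partial_\beta Q_0(\lambda_n)}=\prod_{n'\ne n}\Big(1+\frac{\beta-\lambda_n}{\lambda_n-\lambda_{n'}}\Big).$$
Each factor has modulus at least $1/2$, because $\lambda_n$ is nearest. By (\ref{sep}) and (\ref{logsum}), the factors with $h|n-n'|\le\delta$ contribute $O(\delta\log(1/\delta))/h$ to the logarithm of the modulus. By (\ref{sep}) and (\ref{growth}), the rest contribute at most $C_\delta|\beta-\lambda_n|/h$ in absolute value. Since $\delta$ is arbitrary, Lemma \ref{limits} finishes the proof.
\end{proof}

\section{Pairing of the uphill and downhill eigenvalues}\label{pairing}

This is the central step. The sign of $b_n$ decides whether $\lambda_n$ has a partner among the zeros of $Q_{-1}$.

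\begin{proposition}\label{pair}
Let $w$ lie in a compact subset of $\{0<\arg w<2\pi/3\}$ and let $\sigma>0$. There is a $\delta>0$ such that the following hold for small $h$.
\begin{enumerate}
\item[(i)] If $b_n\le-\sigma$, then $Q_{-1}$ has no zero within $\delta$ of $\lambda_n$.
\item[(ii)] If $b_n\ge\sigma/2$, then $Q_{-1}$ has exactly one zero $\tilde\lambda_n$ within $e^{-\sigma/4h}$ of $\lambda_n$. It is simple, and $h\log|\lambda_n-\tilde\lambda_n|=-b_n+o(1)$.
\item[(iii)] If $b_n\ge\sigma$, then every zero of $Q_{-1}$ within $\delta$ of $\lambda_n$ is one of the $\tilde\lambda_{n'}$ in (ii).
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\beta$ be a zero of $Q_{-1}$ within $\delta$ of $\lambda_n$, and let $\lambda_{n'}$ be the nearest zero of $Q_0$. For small $\delta$, (\ref{growth}) and (\ref{sep}) make $h|n-n'|$ so small that $|b_n-b_{n'}|\le\sigma/4$. By (\ref{TQ}) we have $|Q_0|=|Q_1|$ at $\beta$. So Lemma \ref{local} gives
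$$|\beta-\lambda_{n'}|=e^{-(b_{n'}+o(1))/h},$$
where the $o(1)$ is at most $\sigma/4$ in modulus for small $\delta$ and $h$. This proves (i), and it reduces (iii) to (ii).

Suppose $b_n\ge\sigma/2$. By (\ref{sep}) and Lemma \ref{local}, $|Q_0|>|Q_1|$ on the circle $|\beta-\lambda_n|=e^{-\sigma/4h}$. By Rouch\'e's theorem and (\ref{TQ}), $TQ_{-1}$ has exactly one zero $\tilde\lambda_n$ inside, and it is simple. Lemma \ref{local} gives its distance from $\lambda_n$. We must show that it is a zero of $Q_{-1}$ and not of $T$.

Move $w$ along the segment $w+s\omega$, $0\le s\le s_1$, where $s_1$ is large and independent of $h$. The segment stays in $0<\arg w<2\pi/3$, and $b_n$ increases along it by Lemma \ref{classical}(i). So $\tilde\lambda_n$ is defined and continuous on the whole segment. At each point it is a zero of exactly one of $T$ and $Q_{-1}$. By connectedness it is always a zero of the same one. It therefore suffices to show that $T(w_1,\tilde\lambda_n)\ne0$ at $w_1=w+s_1\omega$.

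As a function of $\zeta=w^{3/4}$, $\lambda_n$ maps the right half plane into itself. By the Schwarz lemma,
$$|\lambda_n(w_1)|\le C(1+|\zeta|^2)/\Re\zeta\le C|w_1|^{7/4},$$
with $C$ independent of $s_1$. Suppose $T(w_1,\beta)=0$ with $|\beta|\le2C|w_1|^{7/4}$. Then $\psi_0$ and $\psi_{-2}$ are proportional. Hence $v=t^{1/2}\psi_0$ decays at both ends of the line $t=e^{-2\pi i/3}(|w_1|/4+ix)$, $x\in\mathbb R$. On this line
$$h^2v_{xx}=e^{-i\pi/3}\Big(t+w_1-\frac\beta t+\frac{\mu^2-h^2/4}{t^2}\Big)v .$$
The real part of the coefficient is at least $-|w_1|/4+|w_1|/2-O(|w_1|^{3/4})$, which is positive for large $s_1$. Multiplying by $\bar v$ and integrating gives $v=0$, a contradiction.
\end{proof}

Let $w\in\Sigma$. Define $S(w,\nu,\mu)=\max(\Re b,0)$ if $\arg w>0$, and $S=0$ otherwise. Part (ii) and (\ref{far}) show that $S=0$ for $\arg w\le\pi/3$. So $S$ is continuous, and locally Lipschitz in $w$.

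Large zeros of $Q_0$ and $Q_{-1}$ lie in disjoint thin sectors. So (ii) and (\ref{growth}) show that $S=0$ for large $\nu$, locally uniformly in $w$. Finally, $S=0$ for $\mu>\mu_1$ and $|w|<R$, since $A_m^{-1}$ is then uniformly bounded.

\section{Resonances of hydrogen}\label{hydrogen}

For $w\in\Sigma$ the resonances in the channel $m$ are the zeros of the holomorphic functions
$$F_n(w)=\frac{Q_{-1}(w,\lambda_n(w)-\eps)}{Q_{-1}(w,\lambda_n(w))}=\prod_{Q_{-1}(w,\tilde\lambda)=0}\Big(1-\frac\eps{\lambda_n-\tilde\lambda}\Big).$$
In the next lemma $\eps$ may be any complex number satisfying (\ref{sizes}).

\begin{lemma}\label{string}
$h\log|F_n|-S(\cdot,hn,\mu)\to0$ in $\Lloc(\Sigma)$.
\end{lemma}

\begin{proof}
We may assume that $hn\to\nu$ and that $\mu$ converges. By (\ref{product}), $|E_{-1}|\le e^{C/h}$ for bounded $\beta$. The function $E_{-1}(w,\lambda_n(w))$ has no zeros. For $w>0$ its modulus is at least $e^{-C/h}$, by (\ref{far}). Harnack's inequality gives
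\begin{equation}\label{Elow}
|E_{-1}(w,\lambda_n(w))|\ge e^{-C/h}
\end{equation}
locally uniformly in $\Sigma$. So the subharmonic functions $h\log|F_n|$ are locally bounded above. By compactness it suffices to identify their limit almost everywhere.

Zeros $\tilde\lambda$ at a fixed distance from $\lambda_n$ contribute $O(1)$ in total to $\log|F_n|$, by (\ref{product}). So the limit is zero where $\arg w\le\pi/3$, by (\ref{far}), and where $\Re b<0$, by Proposition \ref{pair}(i). The set $\Re b=0$ has area zero.

Now let $\Re b>0$ on the closure of the double of a small disc $\mathcal D$. For any small $\delta>0$, Proposition \ref{pair} and (\ref{sep}) give, on that double,
$$\log|F_n|=\sum_{h|n-n'|\le\delta}\big(\log|\lambda_n-\tilde\lambda_{n'}-\eps|-\log|\lambda_n-\tilde\lambda_{n'}|\big)+O_\delta(1).$$
The term $n'=n$ equals $(\Re b+o(1))/h$, because $\eps$ is only polynomially small. This is where $Z\ne0$ enters, and it explains why the value of $Z$ does not matter.

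For $n'\ne n$ the function $\tilde\lambda_{n'}$ is holomorphic and exponentially close to $\lambda_{n'}$. So (\ref{sep}) and (\ref{sepeps}) hold with $\tilde\lambda_{n'}$ in place of $\lambda_{n'}$. Both logarithms are subharmonic and bounded above on the double of $\mathcal D$. Hence their norms in $L^1(\mathcal D)$ are at most $C(1+|\log(h|n-n'|)|)$, with $C$ independent of $\delta$. Apply (\ref{logsum}) and let $\delta\to0$.
\end{proof}

Thus each pair $(n,m)$ gives a string of resonances along the curve $\Re b=0$. We now add up the strings.

Let $z^*=e^{-2\pi i/3}\bar z$ be the reflection in the bisector of $\mathcal S$. One side of this line is the half plane $\mathbb H=\{z:-\pi/3<\arg(-z)<2\pi/3\}$. For $z\in\mathbb H$ put
$$U_\mu(z)=U_\mu(z^*)=\int_0^\infty S(-z,\nu,\mu)\,d\nu,\qquad U=4\int_0^\infty U_\mu\,d\mu .$$

Suppose $-2\pi/3<\arg z<-\pi/3$. Let $\mathcal M_z$ be the set of $\mu>0$ with $\Re b(-z,0,\mu)>0$. For $\mu\in\mathcal M_z$, Lemma \ref{classical}(ii) shows that $\Re b(-z,\nu,\mu)=0$ for exactly one $\nu>0$. Let $\beta_{z,\mu}$ be the corresponding value of $\lambda$. Define
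\begin{equation}\label{rho}
\rho(z)=\rho(z^*)=8\int_{\mathcal M_z}\Big(\int_{\mathbb C}\frac{dA(t)}{|t^3-zt^2-\beta_{z,\mu}t+\mu^2|}\Big)^{-1}d\mu,
\end{equation}
and put $\rho=0$ elsewhere. By Lemma \ref{classical}(iii), $\mathcal M_z$ contains all small $\mu$, so (\ref{rho}) is positive. The condition defining $\beta_{z,\mu}$ is Boutroux's condition that the periods of $\sqrt p\,dt/t$ be imaginary. Scaling shows that $U$ and $\rho$ are homogeneous of degrees $9/2$ and $5/2$.

\begin{theorem}\label{main}
Let $Z\ne0$ and $W=0$. Then $\rho$ is locally integrable. For every continuous $\chi$ of compact support in $\mathbb C$,
\begin{equation}\label{weyl}
f^3r^{-9/2}\sum_{z\ {\rm resonance\ of}\ H_f}\chi(z/r)\longrightarrow\int\chi\rho\,dA
\end{equation}
as $fr^{-3/2}\to0$ with $f\le f_0$ and $r\ge r_0$.
\end{theorem}

Taking $r=1$ gives law 1) of the Introduction, and fixing $f$ gives law 2).

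\begin{proof}
In terms of the eigenvalues (\ref{spec}),
$$\frac{D_m}{D_m^0}=\prod_a\Big(1-\frac\eps a\Big)\exp\Big(\frac\eps{a+M}+\frac{2M\eps+\eps^2}{2(a+M)^2}\Big).$$
A factor with $|a|>1$ has logarithm $O(h|a+M|^{-2})$. There are $O(h^{-2})$ other factors. So by Lemma \ref{schatten},
\begin{equation}\label{small}
\log|D_m/D_m^0|=\sum_{|a|\le1}\log|1-\eps/a|+O(1/h).
\end{equation}

Let $z$ lie in a compact subset of $\mathbb H\cap\mathbb D$. If $|a|\le1$ then $\lambda_n$ is bounded, so $hn\le\nu_1$ for some constant $\nu_1$, by (\ref{growth}). By (\ref{product}), the right side of (\ref{small}) equals $\sum_{hn\le\nu_1}\log|F_n|+O(1/h)$. Lemma \ref{string} now gives
\begin{equation}\label{channel}
h^2\log|D_m/D_m^0|-U_\mu\to0
\end{equation}
in $\Lloc(\mathbb H\cap\mathbb D)$, uniformly for $\mu$ in compact subsets of $(0,\infty)$.

The map $\beta\mapsto\omega\bar\beta$ sends the zeros of $Q_0$ and $Q_{-1}$ at $z$ to the zeros of $Q_{-1}$ and $Q_0$ at $z^*$. So the sum in (\ref{small}) at $z^*$ is the same sum at $z$ with $\eps$ replaced by $\eps^*=-\omega\bar\eps$. Hence (\ref{channel}) also holds on the other side of the line. By Lemma \ref{crude} and compactness it holds in $\Lloc(\mathbb D)$.

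Now sum over $m$. The spacing of $\mu$ is $h/2$ and there are two signs of $m$. By Lemma \ref{crude}, the channels with $\mu<\mu_0$ contribute $O(\mu_0+h)$ to the normalized sum below. Letting $\mu_0\to0$ after $h\to0$, we obtain
$$h^3\sum_{\mu\le\mu_1}\log|D_m/D_m^0|\to U\quad\text{in }\Lloc(\mathbb D).$$
The $D_m^0$ and the omitted $D_m$ have no zeros, and $R$ is arbitrary. So Proposition \ref{link} gives (\ref{weyl}) with the positive measure $\Delta U/2\pi$ in place of $\rho\,dA$.

It remains to compute this measure. For $0<\arg w<2\pi/3$ we have $\Delta S=|\partial_wb|^2\delta(\Re b)$. Integrating in $\nu$ by Lemma \ref{classical}(ii), and then in $\mu$, gives $\Delta U=2\pi\rho$ off the line of symmetry. Near the ray $\arg z=2\pi/3$ we have $U=0$. By homogeneity there is no mass at the origin.

Near the ray $\arg z=-\pi/3$ write $w=\omega(\sigma-i\tau)$ with $\sigma>0$. Then $U$ is even in $\tau$. Since $-i\omega=e^{i\pi/6}$, Lemma \ref{classical}(i) shows that $U$ is non-increasing in $|\tau|$. Let $\chi_1(\sigma)\ge0$ be a test function. Let $\chi_2(\tau)$ be an even test function, equal to one near $0$ and non-increasing in $|\tau|$. Integration by parts gives $\int U\chi_1\chi_2''\le0$, so
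$$\langle\Delta U,\chi_1\chi_2\rangle\le\int U\chi_1''\chi_2 .$$
The right side tends to zero as the support of $\chi_2$ shrinks. So this ray carries no mass either.
\end{proof}

\section{Compactly supported perturbations}\label{perturb}

Most of the resonances just counted have $|m|$ of order $1/h$. The centrifugal barrier then shields the support of $\cW$ by a factor $h^{c/h}$, which is smaller than any $e^{-C/h}$. We show that for most $z$ this outweighs the growth of the resolvent.

We use Cartan's lemma \cite{Le}: a monic polynomial of degree $N$ has modulus at least $\delta^N$ outside a union of discs whose radii add up to at most $2e\delta$.

\begin{lemma}\label{shield}
Let $\mu_0>0$. There is a set $\mathcal E\subset\mathbb D$, whose area tends to zero with $h$, such that for $z\in\mathbb D\setminus\mathcal E$ and all $\mu\ge\mu_0$,
$$\|1_{\{|y|\le\sqrt h\}}(A_m(z)-\eps)^{-1}\|\le C .$$
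\end{lemma}

\begin{proof}
We may assume $\mu\le\mu_1$. We first show that for any $\delta>0$, outside a set of area $o(1)$,
\begin{equation}\label{resbound}
\|(A_m(z)-\eps)^{-1}\|\le h^{-\delta/h}\qquad\text{for all }\mu_0\le\mu\le\mu_1 .
\end{equation}
It is enough to work on a compact subset of $\mathbb H\cap\mathbb D$ or of its mirror image.

\emph{A lower bound for $F_n$.} Since $S$ is Lipschitz, Lemma \ref{string} shows that for small $h$, $F_n$ has at most $C\varrho/h$ zeros in a disc of fixed small radius $2\varrho$. Divide $F_n$ by the monic polynomial with these zeros. The logarithm of the modulus of the quotient is harmonic, with $L^1$ norm $O(1/h)$. By Cartan's lemma,
$$|F_n|\ge e^{-C_\varrho/h}h^{2C\varrho/h}$$
on the concentric disc of radius $\varrho$, outside a set of area $O(h^4)$. There are $O(h^{-2})$ pairs $(n,m)$ with $hn$ bounded. Taking $\varrho$ small, we get $|F_n|\ge h^{\delta/2h}$ for all of them at once, outside a set of area $O(h^2)$.

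\emph{The resolvent.} Let $\Gamma$ be the boundary of $\{|\beta|>K,\ |\arg\beta|<\pi/12\}$, with $K$ large. Put
$$G(\beta)=(\beta-L)^{-1}\otimes(\beta-\eps+L')^{-1}.$$
The form bounds of Lemma \ref{schatten} give $\|G\|\le C|\beta|^{-2}$ on the two rays of $\Gamma$. The formula for the inverse of a sum of commuting operators \cite{DG} reads
$$(A_m-\eps)^{-1}=\frac1{2\pi i}\int_\Gamma G\,d\beta+\sum_{|\lambda_n|<K}\operatorname{Res}_{\beta=\lambda_n}G .$$
For trace class $X$ we have $\|(1+X)^{-1}\|\le e^{\|X\|_1}/|\det(1+X)|$. So for bounded $\beta$,
$$\|G(\beta)\|\le e^{C/h}\big/|E_0(w,\beta)E_{-1}(w,\beta-\eps)| .$$
By the minimum modulus theorem \cite{Le} we can choose $K$ in a fixed interval so that $\|G\|\le e^{C/h}$ on $|\beta|=K$. By (\ref{product}), (\ref{growth}) and (\ref{sep}), $|\partial_\beta E_0(w,\lambda_n)|\ge e^{-C/h}$. Together with (\ref{Elow}), this bounds the $n$th residue by $e^{C/h}/|F_n|$. That proves (\ref{resbound}) in $\mathbb H$.

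In the mirror image, close the two rays of $\Gamma$ with the other arc of $|\beta|=K$. The residues which then occur are those at the points $\tilde\lambda+\eps$ inside the circle. The reflection in the proof of Theorem \ref{main} turns their bounds into the ones just found, with $\eps^*$ for $\eps$. This completes the proof of (\ref{resbound}).

\emph{The barrier.} Fix a small $\delta_0>0$ and put
$$\tau=(\sqrt h/\delta_0)^{\mu/h},\qquad\vartheta=\Big(\min\big(1,(\sqrt h/|y|)^{\mu/h}\big)-\tau\Big)_+ .$$
The weight $\vartheta$ is supported in $|y|\le\delta_0$, where there is no distortion. There
$$\frac{\mu^2}\xi+\frac{\mu^2}\eta\ge\frac{4\mu^2}{|y|},\qquad
h^2(\xi\vartheta_\xi^2+\eta\vartheta_\eta^2)\le\frac{2\mu^2\vartheta^2}{|y|}+\frac{2\mu^2\tau^2}{\sqrt h}.$$
Taking the real part of $((A_m-\eps)u,\vartheta^2u)$, we get for small $\delta_0$
$$\|\vartheta u\|\le\|(A_m-\eps)u\|+C\tau h^{-1/4}\|u\| .$$
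Since $\tau\le h^{\mu_0/3h}$, the lemma follows from (\ref{resbound}) with $\delta=\mu_0/4$.
\end{proof}

We will combine this with the identity
\begin{equation}\label{mult}
{\det}_3\big((1+J)(1+X)\big)={\det}_3(1+J)\,{\det}_3(1+X)\,e^{\tr(J^2X+JX^2+\frac12(JX)^2)} .
\end{equation}
For finite rank operators it follows from the definition of ${\det}_3$, and in general by continuity.

\begin{theorem}\label{axial}
Let $Z\ne0$, and let $W$ be real, bounded, compactly supported and axially symmetric. Then (\ref{weyl}) holds with the same $\rho$.
\end{theorem}

\begin{proof}
Let $\mu_0\le\mu\le\mu_1$, $z\notin\mathcal E$, and $J=\cW(A_m-\eps)^{-1}$. By (\ref{sizes}) and Lemma \ref{shield}, $\|J\|\le Ch$. The resolvent identity gives
$$J=\big(\cW+(M+\eps)J\big)(A_m+M)^{-1},$$
so $\|J\|_3\le Ch\cdot h^{-2/3}$. Then (\ref{mult}) gives $\log|D_m^W/D_m|=O(1/h)$. Hence
$$h^3\sum_{\mu_0\le\mu\le\mu_1}\log|D_m^W/D_m|\to0$$
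in measure. By Lemma \ref{crude} and compactness it tends to zero in $\Lloc(\mathbb D)$. The channels with $\mu<\mu_0$ contribute $O(\mu_0+h)$ by the same lemma, and those with $\mu>\mu_1$ have no resonances in $\mathbb D$. Apply $\Delta$ and use Theorem \ref{main}.
\end{proof}

Without the symmetry, $W$ couples the shielded channels to the others. The same estimates then give only an upper bound for the determinant. We get the lower bound by varying the coupling constant.

\begin{theorem}\label{generic}
Let $Z\ne0$, and let $W$ be real, bounded and compactly supported. Let $f_j\le f_0$ and $r_j\ge r_0$ satisfy $\sum_jf_jr_j^{-3/2}<\infty$. Then for almost every real $g$, (\ref{weyl}) holds along $(f_j,r_j)$ for the operator $-\Delta-Z/|x|+gW+fx_1$. In particular, for fixed $f$ and almost every $g$, the number of resonances with $|z|\le r$ is asymptotic to $c_0f^{-3}r^{9/2}$ as $r\to\infty$.
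\end{theorem}

\begin{proof}
Let $\Pi_0$ project on the channels with $\mu<\mu_0$. For complex $g$ put
$$B=A-\eps+(M+\eps)\Pi_0,\qquad1+X=B(A+M)^{-1},\qquad J=\big(g\cW-(M+\eps)\Pi_0\big)B^{-1}.$$
Then $D^{gW}={\det}_3((1+J)(1+X))$ and ${\det}_3(1+X)=\prod_{\mu\ge\mu_0}D_m$.

For $z\notin\mathcal E$ we have, as before, $\|\cW B^{-1}\|=O(h)$ and $\|\cW B^{-1}\|_3=O(1)$. So for $|g|\le h^{-1/2}$ and small $h$, Lemma \ref{schatten} gives
$$\|J\|\le C,\qquad\|J\|_3\le C\mu_0^{1/3}/h,\qquad\|X\|_3\le C/h,$$
with $C$ independent of $\mu_0$. By (\ref{mult}),
$$h^3\log|D^{gW}/D|\le C\mu_0^{1/3}-h^3\sum_{\mu<\mu_0}\log|D_m| .$$
The last term is $O(\mu_0+h)$ in $\Lloc$, and $\mu_0$ is arbitrary. Therefore
$$e(z):=\sup_{|g|\le h^{-1/2}}h^3\log|D^{gW}(z)/D(z)|\ \ge\ 0$$
tends to zero in measure.

Fix $g_0\ge1$ and a point $z$ with $D(z)\ne0$. The entire function $g\mapsto D^{gW}(z)/D(z)$ equals one at $g=0$. By Jensen's formula it has
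$$N\le Ce(z)h^{-3}/\log(1/h)$$
zeros in $|g|\le2g_0$. Divide it by the monic polynomial with these zeros. The quotient is at most $\exp(e(z)h^{-3})$ in modulus for $|g|\le4g_0$, and at least $(2g_0)^{-N}$ at the origin. By Harnack's inequality it is at least $\exp(-Ce(z)h^{-3})$ for $|g|\le g_0$. By Cartan's lemma the polynomial is at least $h^{2N}$ in modulus, except for a set of real $g$ of length $O(h^2)$. For the other $g\in[-g_0,g_0]$,
\begin{equation}\label{twosided}
\big|h^3\log|D^{gW}(z)/D(z)|\big|\le Ce(z).
\end{equation}

By Fubini's theorem, for $g$ outside a set of length $O(h)$, (\ref{twosided}) fails only on a set of $z$ of area at most $h$. By the Borel--Cantelli lemma, for almost every $g$ we have $h^3\log|D^{gW}/D|\to0$ in measure along the given sequence. The functions $h^3\log|D^{gW}|$ and $h^3\log|D|$ are subharmonic and bounded above, and the latter are bounded in $\Lloc$. So the convergence holds in $\Lloc(\mathbb D)$. Theorem \ref{main} gives the first assertion, on taking countably many $R$ and $g_0$.

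For the second assertion take $r_j=2^j$. For $1\le s\le2$, the number of resonances with $|z|\le sr_j$, multiplied by $f^3r_j^{-9/2}$, tends to $c_0s^{9/2}$. The convergence is uniform in $s$ by monotonicity.
\end{proof}

\section{Appendix - The classical actions in the sector $0<\arg w<2\pi/3$}

We prove Lemma \ref{classical}. For $w>0$ and $\nu>0$ put
$$I_k=\int_{t_1}^{t_2}\frac{t^k\,dt}{\sqrt{-p}},\qquad J_0=\int_{t_2}^\infty\frac{dt}{\sqrt p},\qquad
J_1=\lim_{\tau\to\infty}\Big(\int_{t_2}^\tau\frac{t\,dt}{\sqrt p}-2\tau^{1/2}\Big).$$
Legendre's relation for these elliptic integrals is $I_1J_0-I_0J_1=2\pi$. Differentiating (\ref{action}) gives $\partial_\nu\lambda=2\pi/I_0$ and $\partial_w\lambda=I_1/I_0$. Then (\ref{b}) gives
\begin{equation}\label{derivs}
\partial_wb=J_1-J_0I_1/I_0=-2\pi/I_0,\qquad\partial_\nu b=-2\pi J_0/I_0 .
\end{equation}

To continue these formulas we locate the roots of $p$ when $\alpha=\arg w\in[0,2\pi/3)$. Take eigenfunctions $\phi$ with $h\to0$, $hn\to\nu$ and $h|m|/2\to\mu$, and put $v_h=ht\phi'/\phi$. By (\ref{eq}), $htv_h'+v_h^2\to p$. In each of the sectors (\ref{sectors}), $v_h$ is holomorphic and its imaginary part has a fixed sign. So the $v_h$ form a normal family. The limit $\infty$ is excluded by the equation for $1/v_h$. A limit $v$ satisfies $v^2=p$, so it is not constant. By the open mapping theorem $\Im v\ne0$. Hence $p$ has no roots in the sectors (\ref{sectors}).

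The roots move continuously with $w$ and never vanish. So $t_1$ and $t_2$ remain in $-\alpha/2\le\arg t\le0$. Since $t_1t_2t_3=-\mu^2$, we have $0\le\arg(-t_3)\le\alpha$. Thus on the segment
$$t(\theta)=\tfrac12(t_1+t_2)+\tfrac12(t_1-t_2)\cos\theta,\qquad0\le\theta\le\pi,$$
both $t$ and $t-t_3$ are non-zero, and $-\alpha/2\le\arg(t-t_3)\le\alpha$. The formulas
$$I_0=\int_0^\pi\frac{d\theta}{\sqrt{t(\theta)-t_3}},\qquad
\nu=\frac{(t_2-t_1)^2}{4\pi}\int_0^\pi\frac{\sqrt{t(\theta)-t_3}}{t(\theta)}\sin^2\theta\,d\theta$$
therefore continue holomorphically. The first shows that $I_0\ne0$ and $-\alpha/2\le\arg I_0\le\alpha/4$. With (\ref{derivs}) this proves (i). The formula for $\partial_wb$ extends to $\nu=0$ by continuity.

For $\nu>0$ the second formula gives $t_1\ne t_2$, so the roots are simple. Its right side has $\beta$ derivative $I_0/2\pi\ne0$. So $\lambda$ is smooth in $(w,\nu)$ by the implicit function theorem, and so is $b$, by integrating $\partial_wb$. Both formulas in (\ref{derivs}) persist by continuation. Along the way $2J_0$ and $2iI_0$ remain an oriented basis of the periods of $dt/\sqrt p$. The area of the period parallelogram is
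$$4\Re(J_0\bar I_0)=2\int_{\mathbb C}\frac{dA(t)}{|p(t)|}.$$
Substituting this in (\ref{derivs}) gives (ii).

Finally, let $w>0$ and $(\nu,\mu)\to0$. Then $\lambda\to0$ and $t_2\to0$, so (\ref{b}) tends to $-\frac43w^{3/2}$. By (i) and conjugation, $\Re\partial_wb<0$ throughout $\Sigma$. Vitali's theorem extends the convergence to $\Sigma$, which proves (iii).

\end{document}
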